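\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\S{\mathbb S}
\def\e{\varepsilon}\def\ngl{O(\varepsilon^\infty)}
\def\F{\mathcal F}\def\cE{\mathcal E}\def\cP{\mathcal P}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cV{\mathcal V}\def\cH{\mathcal H}\def\ob{\mathcal O}
\def\nn{\mathfrak n}\def\sq{\mathsf q}\def\sH{\mathsf H}\def\sR{\mathsf R}\def\sS{\mathsf S}\def\sT{\mathsf T}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\dv}{div}

\title{Gaussian fluctuations of the localization ball\\ for Brownian motion among random obstacles in every dimension}
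\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Center a ball of fixed radius at each point of a Poisson process on $\R^d$, and condition a Brownian motion, jointly with the obstacles, to survive up to time $T$. Its Wiener sausage is known to be close to a Euclidean ball of radius $\rho\asymp T^{1/(d+2)}$. For every $d\ge2$, every intensity and every obstacle radius, we prove a central limit theorem for the deviation from this ball. Averaged against smooth functions, the boundary is displaced by $\rho^{1-d/2}$ times an explicit Gaussian field on the sphere, which has the regularity of the trace of a Gaussian free field. In particular, the volume of the sausage has Gaussian fluctuations of order $\rho^{d/2}$. Earlier results in this direction, going back to Sznitman (1991), Bolthausen (1994) and Povel (1999), were laws of large numbers with polynomial error bounds.
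\end{abstract}

\section{Introduction}

For $d\ge2$ and $\nu,a>0$, we put a closed ball of radius $a$, called an obstacle, at each point of a Poisson process of intensity $\nu$ on $\R^d$. We then start a standard Brownian motion at the origin, and condition the pair on the event that no obstacle is hit up to time $T$. The resulting law of the path is the Donsker--Varadhan measure
\[
d\mu_T\propto e^{-\nu|W_T|}\,d\mathbf P ,
\]
where $\mathbf P$ is Wiener measure and the sausage $W_T$ is the closed $a$-neighborhood of the path. Under $\mu_T$ the sausage resembles a ball of radius
\[
\rho=\Big(\frac{j^2T}{\nu d|B_1|}\Big)^{1/(d+2)},
\]
where $B_1$ is the unit ball and $j$ is the first positive zero of the Bessel function $J_{d/2-1}$. Our result identifies the fluctuations around this ball.

For a function $F$, let $F^{(k)}$ be the component of degree $k$ in the expansion of $F$ in spherical harmonics on the unit sphere $\S$. Set
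\begin{equation}\label{eq:q}
q_0=\frac{d+2}2,\qquad q_k=k+d-1-\frac{jJ_{k+d/2}(j)}{J_{k+d/2-1}(j)}\quad(k\ge1).
\end{equation}
The recurrence for Bessel functions gives $q_1=0$. The fraction in \eqref{eq:q} is positive and decreasing in $k$ by its partial fraction expansion, so $k-1\le q_k\le k+d$.

\begin{thm}\label{thm:main}
Fix $d\ge2$ and $\nu,a>0$. Let $\mathsf z_T$ be the barycenter of $W_T$. For $F\in C^\infty(\R^d)$ put
\[
\mathsf W_T(F)=\int_{W_T}F\Big(\frac{x-\mathsf z_T}{\rho}\Big)dx ,
\]
and let $\mathsf m_T(F)$ be a median of $\mathsf W_T(F)$ under $\mu_T$. Then, as $T\to\infty$,
\[
\rho^{-d/2}\big(\mathsf W_T(F)-\mathsf m_T(F)\big)\Longrightarrow\mathsf h(F)
\]
jointly for any finite family of test functions. Here $\mathsf h$ is the centered Gaussian field on $\S$ with
\begin{equation}\label{eq:var}
\Var\mathsf h(F)=\frac1{2\nu}\sum_{k\ne1}\frac{\|F^{(k)}\|^2_{L^2(\S)}}{q_k}.
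\end{equation}
In particular, $\rho^{-d/2}(|W_T|-\mathsf m_T(1))$ converges to a centered normal law with variance $\frac{d|B_1|}{(d+2)\nu}$.
\end{thm}

Thus the boundary behaves like a graph over a sphere, with height fluctuation $\rho^{1-d/2}\mathsf h$. Since $q_k\sim k$, the covariance of $\mathsf h$ has the singularity of the Green function of $\R^d$. For $d\ge3$ the displacement being resolved is far smaller than a single obstacle, and the limit does not depend on $a$. The degree one is absent because of the centering. The theorem concerns the annealed law in the continuum; we do not treat the lattice or the quenched law.

\subsection{Background and related results}

Donsker and Varadhan \cite{DV} found the logarithmic asymptotics of the survival probability. It is obtained by minimizing a volume plus a principal Dirichlet eigenvalue, and the minimizers are balls by the Faber--Krahn inequality. Confinement of the path to such a ball was proved by Sznitman \cite{Sz91} and Bolthausen \cite{Bo} in the plane, and by Povel \cite{Po} for $d\ge3$; see also \cite{Sz98}. Fukushima \cite{Fu} proved the law of large numbers for $|W_T|$.

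On the lattice, Ding, Fukushima, Sun and Xu \cite{DFSX20} and Berestycki and Cerf \cite{BC} showed that the range fills the ball. In \cite{DFSX20} the boundary is placed in a shell of width $\rho^{1-c}$, and its size is bounded by $\rho^{d-1}(\log\rho)^C$. In dimension one the range is an interval, and limit laws are available \cite{Sc,Bou}.

For the quenched law, Ding and Xu \cite{DX19} localized the walk in a region of poly-logarithmic volume, and asked for the volume and shape of the island and for the geometry of the range. The island was later shown to be a single ball free of obstacles \cite{DX20,DFSX21}. The next question, that of the fluctuations of the surface of the localization ball, was raised in \cite[Section 1.4]{DX20}, where the annealed formulation is singled out, and again in \cite{DFSX20}. We know of no published limit law for these fluctuations in any dimension $d\ge2$. Theorem~\ref{thm:main} gives one for the original model of \cite{DV}.

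\subsection{Future directions}
\begin{itemize}
\item Treat Bernoulli obstacles on $\mathbb Z^d$. Our proof uses infinitesimal translations, which the lattice lacks.
\item Show that the modes of degree at least two of the quenched island have the law \eqref{eq:var}.
\item Expand the centering $\mathsf m_T$ up to an error $o(\rho^{d/2})$.
\end{itemize}

\subsection{A word on proof strategy}

The numbers $q_k$ describe the second variation of the Donsker--Varadhan functional at the ball, so \eqref{eq:var} is what Laplace's method suggests. The difficulty is that the true free energy differs from this functional by a surface term of order $\rho^{d-1}$. A deformation on the scale of the fluctuations changes that term by about $\rho^{d/2-1}$, which is unbounded for $d\ge3$. We never compute the surface term. We show that it does not contribute to the Hessian of the free energy.

After a rough description of the clearing in Section~\ref{sec:rough}, we introduce as an auxiliary variable a noisy copy $g$ of the ground state on a sphere slightly inside the clearing. Given $g$, the obstacles form a system in a thin layer. In Section~\ref{sec:mono} we show that this system is positively correlated. Hence the response of the interface to a change of $g$ has a nonnegative kernel.

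The key step is that this kernel is local (Section~\ref{sec:local}). We compare the balance of forces for two ordered values of $g$. The normal pressure changes by the response divided by the width of the layer. Every other term is bounded by the response divided by the lateral scale of the test function. For a thin layer the first term dominates, and this bounds the response.

Translation invariance determines the action of the kernel on harmonics of degree one. A nonnegative local kernel is determined on all slowly varying functions by this information. In Section~\ref{sec:convex} we deduce that the law of $g$ is log-concave, with the predicted Hessian. The central limit theorem and its transfer to the sausage are in Section~\ref{sec:clt}.

\subsection{Comparison to earlier works}

The works above control the shape through bounds on the partition function, whose errors are at least of surface order. We use such bounds only in Section~\ref{sec:rough}. Lemma~\ref{lem:lip} there combines the removal of obstacles, as in \cite{DX19,DFSX20}, with the harmonic replacement of Alt and Caffarelli \cite{AC}.

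Several later tools are borrowed from statistical mechanics. Lemma~\ref{lem:soup} is a representation of Widom--Rowlinson type \cite{WR}, and Lemma~\ref{lem:newman} is a form of Newman's covariance comparison \cite{Ne}. Sum rules from translation invariance go back to Wertheim's theory of fluid interfaces \cite{We}. Convexity after Gaussian smoothing appears in \cite{BB}, and its use for free field limits in \cite{NS}. The main new ingredient is the locality estimate of Proposition~\ref{prop:local}.

Besides standard elliptic estimates, we use the following four results.
\begin{itemize}
\item[(C)] With $\mu_T$-probability tending to one, the path stays in the ball of radius $3\rho$ around the origin \cite{Sz91,Po}.
\item[(FK)] For an open set $\Omega$ of finite volume and a ball $B$ of the same volume, the principal eigenvalues satisfy $\lambda(\Omega)/\lambda(B)-1\ge c_d\min_z(|\Omega\triangle(B+z)|/|B|)^2$ \cite{BDV}.
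\item[(GK)] Consider two point processes on a Polish space with positive densities $w,w'$ relative to a finite Poisson process. Suppose that $w(\Gamma\cup\{\gamma\})/w(\Gamma)\le w'(\Gamma'\cup\{\gamma\})/w'(\Gamma')$ whenever $\Gamma\subset\Gamma'$. Then they can be coupled so that the first is contained in the second. If the condition holds with $w'=w$, increasing functions are positively correlated \cite{GK}.
\item[(BL)] Under a density proportional to $e^{-V}$ on a convex set, with $\nabla^2V>0$, one has $\Var\phi\le E\langle\nabla\phi,(\nabla^2V)^{-1}\nabla\phi\rangle$ \cite{BL}.
\end{itemize}

\subsection{Notation convention}

From now on, length is measured in units of $\rho$ and time in units of $2\rho^2$. Put
\[
N=\nu\rho^d,\qquad \e=a/\rho,\qquad m=d|B_1|/(2j^2).
\]
The Brownian motion then has generator $\Delta$ and runs up to time $Nm$, and its sausage is denoted by $W$. The centers form a Poisson process $\omega$ of intensity $N$, with law $\P$ and expectation $\E$. The union of the obstacles, which have radius $\e$, is $\ob$. Note that $N\e^d$ is a constant.

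We write $r=|x|$, $n=x/|x|$ and $B_R=B(0,R)$. Functions on concentric spheres are identified through $n$, and are extended to be constant along rays. Let $U$ be the regular radial solution of $\Delta U+j^2U=0$ with $U'(1)=-1$, and let $U^+=U1_{B_1}$. Then $U(1)=0$, and $\|U^+\|_2^2=m$ by Rellich's identity.

Constants $c,C$ depend only on $(d,\nu,a)$ and on a fixed test function. The letter $K$ stands for a quantity bounded by a fixed power of $\log(1/\e)$. All three may change from line to line. A quantity is \emph{negligible}, written $\ngl$, if it is $O(\e^k)$ for every $k$. An event holds \emph{with overwhelming probability} if its complement has negligible probability. Finally,
\[
\delta=\exp\big(-\sqrt{\log(1/\e)}\big),\qquad\text{so that}\qquad K\ll\delta^{-c}\quad\text{and}\quad\delta^{-C}\ll\e^{-c}.
\]
The other recurring symbols are defined at the following places.
\begin{center}
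\begin{tabular}{llllll}\hline
$\psi,\F,\Sigma,S_0,g_0$&Section \ref{sec:rough}&$s_0,s_1,\eta$&\eqref{eq:scales}&$p,\Lambda,\cP$&\eqref{eq:flux}\\
$\cL,\cK$&\eqref{eq:L}&$X(F)$&\eqref{eq:X}&$\sH,\sR$&\eqref{eq:HR}\\
$\sS_v,\sT,\sigma$&Section \ref{sec:local}&$\cV,\cC,G,\Phi,\sq$&Section \ref{sec:convex}&$\pi$&Section \ref{sec:clt}\\\hline
\end{tabular}
\end{center}

\section{Rough shape of the clearing}\label{sec:rough}

In this section we prove a law of large numbers with polynomial precision. We need it for two laws on environments, each of the form $e^{-N\F}d\P$ up to normalization.

In the \emph{free model}, $D=B_5\setminus\ob$. Let $\lambda$ be the principal Dirichlet eigenvalue of $-\Delta$ in $D$, and let $u\ge0$ be an eigenfunction with $\|u\|_2^2=m$. We set $\psi=u$ and $\F=m\lambda$. The law is denoted by $Q$, and $Z=\E e^{-Nm\lambda}$.

In the \emph{layer model}, $\eta$ is a small positive power of $\e$, fixed in \eqref{eq:scales}, and $D=B_{1+\eta}\setminus\ob$. We restrict to the event $\Sigma$ that $\omega$ has no point with $r<1-\eta+\e$. On $\Sigma$ we have $B_{1-\eta}\subset D\subset B_{1+\eta}$. Put
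\[
r_0=1-\delta,\qquad S_0=\partial B_{r_0},\qquad g_0=U(r_0)\asymp\delta,\qquad \ell_*=j^2/r_0^2 .
\]
The parameters are a function $g$ on $S_0$ and a number $\ell<\ell_*$. Let $\psi\in H^1_0(D)$ be equal to $g$ on $S_0$ and solve $\Delta\psi+\ell\psi=0$ in $D\setminus S_0$. We set
\[
\F=\F(\omega,g,\ell)=m\ell+\int(|\nabla\psi|^2-\ell\psi^2),\qquad d\mu_{g,\ell}\propto1_\Sigma e^{-N\F}d\P .
\]
The parameters are called \emph{$s$-flat} if $\|g-g_0\|_{C^2}+|\ell-j^2|\le s^2$. In both models $\psi$ is extended by zero outside $D$.

\begin{proposition}\label{prop:rough}
There is $c_0=c_0(d)\in(0,1/4)$ with the following property. Let $\e^{1/2}\le s\le\eta^2$. In the free model, and uniformly in the layer model with $s$-flat parameters, the following holds with overwhelming probability for some point $z$, where $z=0$ in the layer model.
\begin{itemize}
\item[(a)] $|\nabla\psi|\le K$.
\item[(b)] $\|\psi-U^+(\cdot-z)\|_\infty\le s^{c_0}$, and $\omega$ has no point in $B(z,1-s^{c_0})$.
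\item[(c)] Every ball of radius $s^{c_0}$ centered in $B_6\setminus B(z,1)$ contains a point of $\omega$. Moreover $\psi$ and $\nabla\psi$ are negligible outside $B(z,1+s^{c_0})$.
\item[(d)] In the free model, the second eigenvalue of $D$ is at least $\lambda+c$.
\end{itemize}
\end{proposition}

The proof compares $\F$ with the volume of a level set of $\psi$ (Lemma~\ref{lem:vol}), establishes (a) (Lemma~\ref{lem:lip}), and then uses the stability of the ball.

Put $\F_*=mj^2+|B_1|$. Emptying $B_{1+\e}$ shows that the normalizing constant of either model is at least $e^{-N(\F_*+Cs)}$. In the free model we may therefore assume $m\lambda\le\F_*+1$. In both models $\psi$ is then bounded, $-\Delta\psi\le C$ off $S_0$, and $\psi$ is at most $C$ times the distance to the outer sphere $\partial B_5$ or $\partial B_{1+\eta}$.

\begin{lemma}\label{lem:vol}
With overwhelming probability, $\F+|\{\psi>s\}|\le\F_*+Cs$.
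\end{lemma}
\begin{proof}
Put $V(t)=\F+|\{\psi>t\}|-\F_*$, and let $P(t)$ be the area of $\{\psi=t\}$. The flux of $\nabla\psi$ through a regular level $t\le s$ is at most $C$. The coarea formula and Cauchy--Schwarz give $P^2\le-CV'$ almost everywhere.

Suppose $V(s)\ge C_1s$, and put $h=\e\log^2(1/\e)$. If $V\le hP$ almost everywhere on $(0,s)$, then $(1/V)'\ge ch^{-2}$, and so $1/V(s)\ge csh^{-2}$. This is impossible because $s\gg h$. Hence $V(t)\ge\max(C_1s,hP(t))$ for some $t$.

Tile space by cubes of side $\e/\sqrt d$. Let $A$ be the union of those cubes which have at least half of their volume in $\{\psi>t\}$. A cube containing a point of $\omega$ lies in $\ob$, so $A$ contains no point. Apply the relative isoperimetric inequality in cubes and in pairs of adjacent cubes. It shows that $|A|\ge|\{\psi>t\}|-C\e P(t)$, and that the number $k$ of boundary faces of $A$ is at most $C\e^{1-d}P(t)$. Therefore
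\[
N(\F+|A|-\F_*)\ge NC_1s/2+ck\log^2(1/\e).
\]
There are at most $(C\e^{-d})^k$ such sets with $k$ faces, and each is empty with probability $e^{-N|A|}$. Summing, the event $V(s)\ge C_1s$ has weight at most $Ce^{-N(\F_*+C_1s/2)}$. We take $C_1$ large.
\end{proof}

\begin{lemma}\label{lem:lip}
With overwhelming probability, $|\nabla\psi|\le K$.
\end{lemma}
\begin{proof}
Let $M=\log(1/\e)$ and fix a point $y$. Consider the event that $B(y,\e)$ contains some $x\in\omega$ and that $\psi>M\e$ somewhere in $B(y,3\e)$. On this event $y$ is at distance more than $6\e$ from the outer sphere.

Remove all points in $B(y,7\e)$, and let $\tilde\psi$ be the harmonic replacement of $\psi$ in $B(y,6\e)$. Then $\tilde\psi\ge\psi-C\e^2$. By Harnack's inequality $\tilde\psi\ge cM\e$ on $B(x,\e)$, where $\psi$ vanishes. Poincar\'e's inequality gives
\[
\int|\nabla\psi|^2-\int|\nabla\tilde\psi|^2=\int|\nabla(\psi-\tilde\psi)|^2\ge cM^2\e^d ,
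\]
while $\int\tilde\psi^2\ge\int\psi^2-C\e^{d+2}$. By the variational principle, the removal lowers $N\F$ by at least $cM^2$. The ball $B(y,7\e)$ is empty with $\P$-probability at least $c$, independently of the rest. So the event has probability at most $Ce^{-cM^2}$.

A union bound over a grid gives $\psi\le M\e$ on $B(x,2\e)$ for all $x\in\omega$. A barrier in $B(x,2\e)\setminus B(x,\e)$ and the interior gradient estimate then give $|\nabla\psi|\le CM$ near $\partial D$. In the layer model we also have $|\nabla\psi|\le C$ for $r\le1-\delta/2$. Thus $f=(|\nabla\psi|-CM)_+$ satisfies $-\Delta f\le Cf+CM$ on $\R^d$ and $\|f\|_2\le C$. The mean value inequality gives $f\le CM$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rough}]
We work on the events of the two lemmas. We first show that, for some $z$,
\begin{equation}\label{eq:L2}
\|\psi-U^+(\cdot-z)\|_2\le s^{c}\qquad\text{and}\qquad\F\ge mj^2-C\sqrt s ,
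\end{equation}
with an exponent depending only on $d$.

\noindent{\bf Step 1: the free model.} Let $R=j/\sqrt\lambda$. The function $(u-s)_+$ has Rayleigh quotient at most $\lambda+Cs$, so $|\{u>s\}|\ge|B_R|-Cs$. Also $m\lambda+|B_R|\ge\F_*+c(R-1)^2$. Lemma~\ref{lem:vol} then gives $|R-1|\le C\sqrt s$ and $|\{u>s\}|\le|B_R|+Cs$.

By (FK), $|\{u>s\}\triangle B(z,1)|\le C\sqrt s$ for some $z$. By (a), $u\le t:=Ks^{1/(2d)}$ outside $B(z,1)$. So $(u-t)_+$ lies in $H^1_0(B(z,1))$ and has Rayleigh quotient at most $j^2+Ct$. The spectral gap of the ball gives \eqref{eq:L2}.

\noindent{\bf Step 2: the layer model.} Put $\Omega=\{\psi>s\}\setminus B_{r_0}$ and $w=\psi-s-U$. The function $\Theta=1-|\nabla U|^2+j^2U^2$ vanishes at $r=1$, and its radial derivative is at least $c$ in the layer. Expanding the square and using Green's formula for $U$, we get
\begin{equation}\label{eq:calib}
\F+|\{\psi>s\}|-\F_*=\int_\Omega(|\nabla w|^2-j^2w^2)+\int_{\Omega\triangle(B_1\setminus B_{r_0})}|\Theta|+O(s).
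\end{equation}

On each ray, $\Omega$ consists of a first interval, starting at $S_0$ where $w=O(s)$, and of later intervals. On a later interval $\psi=s$ at both ends, so $\partial_rw$ has average at least $c$. Its length is therefore at most $C\int|\partial_rw|^2$. Since $|w|\le C\delta$, we obtain $\int_\Omega w^2\le C\delta^2\int_\Omega|\partial_rw|^2+Cs^2$.

By \eqref{eq:calib} and Lemma~\ref{lem:vol}, it follows that $\int_\Omega w^2\le Cs$ and $|\{\psi>s\}\triangle B_1|\le C\sqrt s$, and that the right side of \eqref{eq:calib} is at least $-Cs$. This gives \eqref{eq:L2} with $z=0$.

\noindent{\bf Step 3: conclusion.} By \eqref{eq:L2} and (a), $\|\psi-U^+(\cdot-z)\|_\infty\le s^{c_1}$ for some $c_1=c_1(d)\le1/2$. In particular $B(z,1-Cs^{c_1})$ contains no point.

Put $\theta=s^{c_1/(2d)}$. Call a grid cube of side $\theta$ thin if $\ob$ covers less than a small fixed fraction of it. This has $\P$-probability at most $e^{-cN\theta^d}$. Take a union bound over $z$ in an $\e$-net. The event that, in addition to the above, some cube in $B_7\setminus B(z,1+\theta)$ is thin has weight at most
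\[
\e^{-C}\exp\big(-N(\F_*-Cs^{c_1})-cN\theta^d\big),
\]
so its probability is negligible. Off this event, Poincar\'e's inequality in the cubes gives
\begin{equation}\label{eq:poinc}
\int_{|x-z|>1+C\theta}f^2\le C\theta^2\int|\nabla f|^2\qquad(f\in H^1_0(D)).
\end{equation}

Apply \eqref{eq:poinc} to $\chi\psi$, where the cutoff $\chi$ rises from $0$ to $1$ over a distance $\theta^{3/4}$. The equation for $\psi$ gives $\int|\nabla(\chi\psi)|^2\le\int(|\nabla\chi|^2+C\chi^2)\psi^2$. Hence the $L^2$ mass of $\psi$ outside a sphere drops by a factor $C\theta^{1/2}$ each time the radius grows by $\theta^{3/4}$. It is negligible outside $B(z,1+C\theta^{1/2})$. Pointwise bounds follow from (a) and the barrier used in Lemma~\ref{lem:lip}. This proves (b) and (c).

Finally, by \eqref{eq:poinc}, cutting a function off at distance $\theta^{1/2}$ from $B(z,1)$ raises a bounded Rayleigh quotient by $o(1)$. So the second eigenvalue of $D$ is at least that of $B_1$ minus $o(1)$.
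\end{proof}

We now fix the scales
\begin{equation}\label{eq:scales}
s_1=\e^{c_0/8},\qquad s_0=s_1^{c_0/4},\qquad\eta=s_0^{c_0/4}.
\end{equation}
Parameters that are $s_0$-flat are called \emph{admissible}. For them, with overwhelming probability, there is no point within $\eta/2$ of the sphere $r=1-\eta$, and $\nabla\psi$ is negligible on the sphere $r=1+\eta$.

\section{Monotonicity in the boundary layer}\label{sec:mono}

In Sections~\ref{sec:mono}--\ref{sec:convex} we work in the layer model with admissible parameters. Expectation under $\mu_{g,\ell}$ is written $\E_g$, and $\Var$, $\Cov$ refer to this law. The goal of this section is an ordered coupling for two values of $g$, in which the number of disagreements is controlled by the change of $\psi$ (Lemma~\ref{lem:couple}).

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the product and norm of $L^2(S_0)$. Let $p=-\partial_r\psi$ be the flux on the outer side of $S_0$. The exterior energy is
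\[
\cE=\int_{r>r_0}(|\nabla\psi|^2-\ell\psi^2)=\langle g,p\rangle .
\]
Since $\F-\cE$ does not depend on $\omega$, we have $d\mu_{g,\ell}\propto1_\Sigma e^{-N\cE}d\P$.

Put $S_-=\partial B_{1-\eta}$, and let $\psi_-$ be the solution for the domain $B_{1-\eta}$. Denote its flux through $S_0$ by $\Lambda g$, and its flux through $S_-$ by $p_-$. Solving the equation in the annulus between $S_0$ and $S_-$ gives
\begin{equation}\label{eq:flux}
p=\Lambda g-\cP(\psi|_{S_-}),\qquad p_-=\cP^*g .
\end{equation}
Here $\cP$ is a rotation invariant kernel with
\[
0\le\cP(x,y)\le C\delta^{-d}e^{-c|x-y|/\delta},\qquad\cP1\asymp\delta^{-1}.
\]
The maximum principle gives $0\le\psi\le C\eta$ for $r\ge1-\eta$. Hence, with $p_0=|U'(r_0)|=1+O(\delta)$, we have $|p-p_0|\le\e^c$ for every $\omega\in\Sigma$. Also $p_-\asymp1$.

For $b\ge\delta\log^2(1/\e)$, a function $\chi$ on the sphere is called \emph{$b$-slow} if
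\[
0<\chi\le1,\qquad|\nabla\chi|\le\chi/b,\qquad|\nabla^2\chi|\le\chi/b^2 .
\]
For such $\chi$, both $\cP\chi$ and $\cP^*\chi$ are comparable to $\chi/\delta$, and $|\Lambda\chi|\le C\chi/\delta$.

The response of the flux to a change of $g$ is
\begin{equation}\label{eq:L}
\cL f:=\frac d{dt}\Big|_{t=0}\E_{g+tf}\,p=\Lambda f-\cK f,\qquad \cK f:=\cP\Big(\frac d{dt}\Big|_{t=0}\E_{g+tf}\,\psi|_{S_-}\Big).
\end{equation}
The derivative of $\cE$ in the direction $f$ is $2\langle p,f\rangle$. So $2\cL$ is the Hessian in $g$ of $-N^{-1}\log\E[1_\Sigma e^{-N\cE}]$. Thus $\cL$ is symmetric, and $\cK$ has a smooth symmetric kernel. The energy for $D$ is at most the energy for $B_{1-\eta}$, for all boundary data. Consequently
\begin{equation}\label{eq:varK}
2N\Var\langle p,f\rangle\le\langle f,\cK f\rangle .
\end{equation}

We also need linear statistics of the obstacles. Let $\zeta$ be a smooth radial cutoff which equals $1$ for $r\le1+2\eta$ and $0$ for $r\ge1+3\eta$. Put
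\begin{equation}\label{eq:X}
X(F)=-N^{-1}\sum_{x\in\omega}F(x)\zeta(x),\qquad\cB(F,f)=\frac d{dt}\Big|_{t=0}\E_{g+tf}X(F).
\end{equation}

All expectations that we differentiate have second derivatives bounded by $\e^{-C}$. To estimate a derivative up to $\ngl$, it therefore suffices to estimate the difference quotient at $t=\e^k$ up to $\e^{-C}t$, for each large $k$. Below, $t$ always has this form. For $\|f\|_{C^2}\le\e^{-1}$, Proposition~\ref{prop:rough} also applies to $g+tf$, with $2s_0$ in place of $s_0$.

\subsection{A representation by Brownian paths}

Define a measure $\nn$ on paths as follows. Start a Brownian motion $\gamma$ on $S_-$ with density $p_-$, and stop it at the hitting time $\tau$ of $S_0$. Discard it if it leaves $B_{1+\eta}$, and otherwise give it the weight $e^{\ell\tau}g(\gamma_\tau)$. The total mass of $\nn$ is at most $C\eta$. For a finite set $\Gamma$ of paths, let $A(\Gamma)$ be the part of its closed $\e$-neighborhood lying in $\{r\ge1-\eta+\e\}$.

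\begin{lemma}\label{lem:soup}
Let $\omega$ have law $\P(\cdot\mid\Sigma)$, let $\Gamma$ be an independent Poisson process of intensity $N\nn$, and condition on $\omega\cap A(\Gamma)=\varnothing$. Then $\omega$ has law $\mu_{g,\ell}$. Given $\omega$, the set $\Gamma$ is Poisson, and its starting points have intensity $Np_-\psi$ on $S_-$. The law of $\Gamma$ is positively correlated.
\end{lemma}
\begin{proof}
By the Feynman--Kac formula, the paths avoiding $\ob$ have starting density $p_-\psi$ under $\nn$. By Green's formula,
\[
\langle g,\Lambda g\rangle-\cE=\int_{S_-}p_-\psi=\nn(\gamma\text{ avoids }\ob).
\]
This identifies the law of $\omega$ and the conditional law of $\Gamma$. The law of $\Gamma$ has density proportional to $e^{-N|A(\Gamma)|}$. Adding $\gamma$ multiplies this density by $e^{-N|A(\gamma)\setminus A(\Gamma)|}$, which increases with $\Gamma$. Now apply (GK).
\end{proof}

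Call $\Gamma$ \emph{tame} if two conditions hold. First, its paths have duration at most $\delta^2\log^2(1/\e)$ and diameter at most $\delta\log^2(1/\e)$. Second,
\begin{equation}\label{eq:tame}
N|A(\Gamma)\setminus A(\Gamma\setminus\Gamma_1)|\le|\Gamma_1|\log^2(1/\e)\qquad\text{for all }\Gamma_1\subset\Gamma .
\end{equation}

\begin{lemma}\label{lem:tame}
With overwhelming probability, $\Gamma$ is tame.
\end{lemma}
\begin{proof}
The intensity of $\Gamma$ is at most $N\nn$, and the paths live in a layer of width at most $2\delta$. This gives the bounds on duration and diameter. By the Mecke formula, the expected number of subsets of size $k$ which violate \eqref{eq:tame} is at most $(CN)^ke^{-k\log^2(1/\e)}/k!$. We sum over $k\ge1$.
\end{proof}

\subsection{Two consequences of positive correlations}

\begin{lemma}\label{lem:couple}
Let $0\le f\le1$ be Lipschitz and put $g'=g+tf$. One can couple $\omega\sim\mu_{g,\ell}$ and $\omega'\sim\mu_{g',\ell}$ so that $\omega'\subset\omega$ and the two agree for $r>1+2\eta$. Then $\phi:=\psi'-\psi\ge0$. In particular the kernel $\cK$ is nonnegative. For a $b$-slow $\chi$, put
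\begin{equation}\label{eq:HR}
\sH=N^{-1}\sum_{x\in\omega\setminus\omega'}\chi(x),\qquad\sR=\int_{S_-}\chi\phi+t\langle\chi,f\rangle .
\end{equation}
Under the coupling, $E\sH\le K\,E\sR+\ngl$, with $K$ independent of $b$.
\end{lemma}
\begin{proof}
The measure $\nn$ increases with $g$. By (GK) we may couple the path sets so that $\Gamma\subset\Gamma'$. Obtain $\omega$ and $\omega'$ from one Poisson process, by deleting its points in $A(\Gamma)$ and in $A(\Gamma')$ respectively. The maximum principle gives $\phi\ge0$. The conditional mean of $\sH$ is the integral of $\chi$ over $A(\Gamma')\setminus A(\Gamma)$.

Suppose that $\Gamma'$ is tame. Then $\chi$ varies by a bounded factor along each path. So the part of $A(\Gamma')\setminus A(\Gamma)$ where $\chi>h$ is covered only by paths of $\Gamma'\setminus\Gamma$ with $\chi(\gamma_0)>ch$. Apply \eqref{eq:tame} to these paths and integrate over $h$. Using Lemma~\ref{lem:soup}, we get
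\[
E\sH\le\frac KN\,E\sum_{\gamma\in\Gamma'\setminus\Gamma}\chi(\gamma_0)+\ngl=K\,E\int_{S_-}\chi\,(p_-'\phi+t\psi\,\cP^*f)+\ngl .
\]
The claim follows because $p_-'\le C$, $\psi\le C\eta$ on $S_-$, and $\cP\chi\le C\chi/\delta$.
\end{proof}

\begin{lemma}\label{lem:newman}
Let $V\ge0$ be an increasing function of $\Gamma$ whose moments are polynomially bounded in $1/\e$. Let $M\le\e^{-C}$, and suppose that $V(\Gamma)-V(\Gamma_1)\le M|\Gamma\setminus\Gamma_1|$ whenever $\Gamma$ is tame and $\Gamma_1\subset\Gamma$. Then $\Var V\le M^2\Var|\Gamma|+\ngl$.
\end{lemma}
\begin{proof}
Put $\tilde V(\Gamma)=\min_{\Gamma_1\subset\Gamma}\{V(\Gamma_1)+M|\Gamma\setminus\Gamma_1|\}$. Both $\tilde V$ and $M|\Gamma|-\tilde V$ are increasing. Hence $\Var\tilde V\le M\Cov(\tilde V,|\Gamma|)$, and Cauchy--Schwarz gives $\Var\tilde V\le M^2\Var|\Gamma|$. Finally, $\tilde V=V$ on tame sets.
\end{proof}

\section{Locality of the response}\label{sec:local}

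This section is devoted to the following estimate.

\begin{proposition}\label{prop:local}
There is $b\le K\delta$ such that, for all admissible parameters and all $b$-slow $f$,
\[
\cK f\le K\delta^{-1}f+\ngl .
\]
\end{proposition}

The proof has two ingredients.
\begin{itemize}
\item Lemma~\ref{lem:ward} says that the forces on the obstacles balance on average, and expresses them through the stress tensor.
\item Lemma~\ref{lem:compare} says that, for two ordered configurations, the change in the stress is bounded \emph{linearly} by $\sH+\sR$.
\end{itemize}

\subsection{Balance of forces}

Let $\sigma=\Delta\psi+\ell\psi$ in $\{r>r_0\}$. This is the positive measure on $\partial D$ with density $|\nabla\psi|$. The stress tensor
\[
\sT=2\nabla\psi\otimes\nabla\psi-(|\nabla\psi|^2-\ell\psi^2)\,\mathrm{Id}
\]
is divergence free in $D\cap\{r>r_0\}$. On $S_0$, for a vector $v$,
\begin{equation}\label{eq:Tn}
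v\cdot\sT n=(v\cdot n)(p^2-|\nabla g|^2+\ell g^2)-2p\,v\cdot\nabla g .
\end{equation}

Let $\zeta_0$ be a smooth radial cutoff which equals $1$ for $1-\eta/2\le r\le3/2$, and vanishes for $r\le1-3\eta/4$ and for $r\ge2$. For a smooth vector field $v$ with $\|v\|_{C^1}\le\e^{-1}$, put
\[
\partial_v=\sum_{x\in\omega}\zeta_0(x)v(x)\cdot\nabla_x,\qquad\sS_v=N^{-1}\sum_{x\in\omega}\dv(\zeta_0v)(x)-\partial_v\cE .
\]
At a point $y$ on the boundary of the obstacle centered at $x$, set $\Upsilon(y)=(v(y)-v(x))\cdot(x-y)/\e$. Set $\Upsilon=0$ on the outer sphere.

\begin{lemma}\label{lem:ward}
The moments of $\sS_v$ are polynomially bounded in $1/\e$, and
\begin{equation}\label{eq:ward}
\E_g\sS_v=0,\qquad N\,\E_g[X(F)\sS_v]=-\E_g\,\partial_vX(F).
\end{equation}
On the event of Proposition~\ref{prop:rough},
\begin{equation}\label{eq:stress}
\sS_v=N^{-1}\sum_{x\in\omega}\dv(\zeta_0v)(x)+\int_{S_0}v\cdot\sT n+\int_{r>r_0}\sT:\nabla v-\int\Upsilon|\nabla\psi|\,d\sigma+\ngl .
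\end{equation}
\end{lemma}
\begin{proof}
The domain $D$ satisfies an exterior ball condition with radius $\e$, so $|\nabla\psi|\le C/\e$. Almost surely, its bounding spheres meet transversally.

For nested domains $D_1\subset D_2$, Green's formula gives $\cE(D_1)-\cE(D_2)=\int\psi_2\,d\sigma_1$. Displace one obstacle, and compare the old and new domains with their intersection. This shows that $\cE$ is Lipschitz in each center, with constant $\e^{-C}$. The solutions converge in $C^1$ up to the smooth part of the boundary as the displacement tends to zero. Dominated convergence then gives Hadamard's formula
\[
\nabla_x\cE=-\int_{\partial B(x,\e)}\frac{x-y}\e\,|\nabla\psi(y)|\,d\sigma(y).
\]

By the Mecke formula and integration by parts, the sum $\sum_{x\in\omega}\dv_x(\zeta_0v\,Ye^{-N\cE})$ has mean zero under $\P(\cdot\mid\Sigma)$, for $Y=1$ and for $Y=X(F)$. This is \eqref{eq:ward}.

For \eqref{eq:stress}, apply the divergence theorem to $\sT v$ in $D\cap\{r>r_0\}$. The edges of $D$ do not contribute, since $\sT$ is bounded. On $\partial D$, the tensor $\sT$ multiplies the normal vector by $|\nabla\psi|^2$. On the event in question the outer sphere contributes $\ngl$, and $\zeta_0=1$ at every center whose obstacle touches $D$.
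\end{proof}

\subsection{Comparison of ordered configurations}

\begin{lemma}\label{lem:compare}
Let $f$ and $\chi$ be $b$-slow, where $b\ge\delta\log^{10}(1/\e)$. In the coupling of Lemma~\ref{lem:couple}, suppose that $|\nabla\psi|\le K$. Then, with $K$ independent of $b$,
\begin{align}
\e\int\chi\,d|\sigma'-\sigma|&\le K(\sH+\sR),\label{eq:cmp1}\\
\int_{r>r_0}\chi\,|\sT'-\sT|&\le K\sR+\e^{-C}t^2 .\label{eq:cmp2}
\end{align}
\end{lemma}
\begin{proof}
Away from the removed obstacles, $D$ and $D'$ agree locally and $\psi\le\psi'$, so $\sigma\le\sigma'$ there. Each removed obstacle has $\sigma$-mass at most $K\e^{d-1}$. Hence $\int\chi\,d(\sigma'-\sigma)_-\le K\sH/\e$.

Put $h=(r-r_0)/\delta$ and $\tilde\chi=\chi\cdot(h-h^2/4)$. Then $(\Delta+\ell)\tilde\chi\le0$ in the layer, $\tilde\chi=0$ on $S_0$, and $\tilde\chi\asymp\chi$ on the supports of $\sigma$ and $\sigma'$. Green's formula for $\phi$ and $\tilde\chi$ gives
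\[
\int\tilde\chi\,d(\sigma'-\sigma)\le t\delta^{-1}\langle\chi,f\rangle .
\]
Together these two bounds prove \eqref{eq:cmp1}.

For \eqref{eq:cmp2}, put $\alpha=\psi'+t^2$ and $\beta=\phi+t^2$, so that $\alpha\ge\beta$. With integrals taken over $r_0<r<1+2\eta$, define
\[
I=\int\chi\Big(\frac\beta\alpha|\nabla\alpha|^2+\frac\alpha\beta|\nabla\beta|^2\Big).
\]
The expression in parentheses dominates $|\nabla\alpha||\nabla\beta|$, $|\nabla\beta|^2$ and $|\nabla\sqrt{\alpha\beta}|^2$. Poincar\'e's inequality along rays, followed by Cauchy--Schwarz, gives
\begin{equation}\label{eq:absorb}
\int\chi\alpha\beta\le C\delta^2I+Ct^4,\qquad\int|\nabla\chi|\big(\beta|\nabla\alpha|+\alpha|\nabla\beta|\big)\le C\frac\delta bI+\e^{-C}t^4 .
\end{equation}
Since $|\sT'-\sT|\le C(|\nabla\alpha||\nabla\beta|+|\nabla\beta|^2+\alpha\beta)$, it suffices to bound $I$.

On $S_0$ we have $\alpha\le C\delta$, $|\partial_r\alpha|\le C$ and $\beta=tf+t^2$. By \eqref{eq:flux} we also have $|\partial_r\beta|\le Ctf/\delta+\cP\phi$ there. So
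\begin{equation}\label{eq:bdry}
\int_{S_0}\chi\big(\beta|\partial_r\alpha|+\alpha|\partial_r\beta|\big)\le C\sR+Ct^2 .
\end{equation}
Next, $\dv(\phi\nabla\psi'-\psi'\nabla\phi)=\psi'\sigma$. Integrating this against $\chi$, and using \eqref{eq:absorb} and \eqref{eq:bdry}, we get
\begin{equation}\label{eq:asigma}
\int\chi\alpha\,d\sigma\le C\sR+C\frac\delta bI+\e^{-C}t^2 .
\end{equation}

Let $\Xi(y)=y\log(y/t^2)-y+t^2$ and $M=\log^2(1/\e)$. On the range of $\alpha$ and $\beta$ we have $0\le\Xi'\le M$ and $0\le\Xi(y)\le My$. For $(y_1,y_2)$ equal to $(\alpha,\beta)$ or $(\beta,\alpha)$,
\[
\frac{y_2}{y_1}|\nabla y_1|^2=\dv\big(y_2\Xi'(y_1)\nabla y_1-\Xi(y_1)\nabla y_2\big)-y_2\Xi'(y_1)\Delta y_1+\Xi(y_1)\Delta y_2 .
\]
We integrate both identities against $\chi$, recalling that $\Delta\alpha=\sigma'-\ell\psi'$ and $\Delta\beta=\sigma'-\sigma-\ell\phi$.

The measure $\sigma'$ does not contribute, because $\alpha=\beta=t^2$ on its support and $\Xi(t^2)=\Xi'(t^2)=0$. The measure $\sigma$ contributes at most $M\int\chi\alpha\,d\sigma$. The terms containing $\ell$ contribute at most $CM\int\chi\alpha\beta$. The divergence terms are controlled by \eqref{eq:absorb} and \eqref{eq:bdry}. With \eqref{eq:asigma} we obtain
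\[
I\le CM\sR+CM\frac\delta bI+\e^{-C}t^2 .
\]
The middle term is absorbed into the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $b_1$ be a large power of $\log(1/\e)$ times $\delta$, and let $f$ and $\chi$ be $b_1$-slow. Take $v=\chi n$, so that $|\nabla v|\le C\chi/b_1$ and $|\Upsilon|\le C\e\chi/b_1$. In the coupling of Lemma~\ref{lem:couple}, \eqref{eq:ward} gives $E[\sS_v'-\sS_v]=0$.

With overwhelming probability, \eqref{eq:stress} holds for both configurations. We subtract term by term. The first term changes by at most $C\sH/b_1$. By Lemma~\ref{lem:compare} and the gradient bound, the third and fourth terms change by at most $K(\sH+\sR)/b_1+\e^{-C}t^2$.

For the second term we use \eqref{eq:Tn}, together with $p'-p=t\Lambda f-\cP\phi$ and $1\le p+p'\le3$. Its change is at most
\[
\frac{Ct}\delta\langle\chi,f\rangle-\frac c\delta\int_{S_-}\chi\phi .
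\]
Taking expectations and using $E\sH\le KE\sR+\ngl$, we find
\[
\frac c\delta\,E\int_{S_-}\chi\phi\le\frac{Ct}\delta\langle\chi,f\rangle+\frac K{b_1}E\sR+\e^{-C}t^2 .
\]
The factor $K$ here does not depend on $b_1$. Choose $b_1$ so that $K/b_1\le c/(2\delta)$, and divide by $t$. Writing $\dot\psi=\frac d{dt}|_{t=0}\E_{g+tf}\psi\ge0$, we conclude that
\begin{equation}\label{eq:weighted}
\int_{S_-}\chi\dot\psi\le C\langle\chi,f\rangle+\ngl .
\end{equation}

Now put $b=100b_1$, let $f$ be $b$-slow, and fix $x\in S_0$ with direction $n_x$. Take
\[
\chi=\exp\Big(-\sqrt{1+|n-n_x|^2/(10b_1)^2}\Big).
\]
Then $\cP(x,\cdot)\le C\delta^{-d}\chi$ and $\langle\chi,f\rangle\le Cb^{d-1}f(x)$. By \eqref{eq:weighted},
\[
\cK f(x)=\cP\dot\psi(x)\le C\delta^{-d}b^{d-1}f(x)+\ngl .\qedhere
\]
\end{proof}

From now on $b$ is fixed as in Proposition~\ref{prop:local}, and slow means $b$-slow.

\begin{cor}\label{cor:var}
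For admissible parameters the following bounds hold.
\begin{itemize}
\item[(a)] $\int\cK(x,y)\,dy\le K/\delta$ and $\int\cK(x,y)|x-y|^2dy\le K\delta$.
\item[(b)] If $\chi$ is slow and $|F|\le\chi$, then $|\cB(F,f)|\le K\langle\chi,|f|\rangle+\ngl\|f\|_\infty$ for Lipschitz $f$.
\item[(c)] $N\Var\langle p,f\rangle\le K\delta^{-1}\|f\|^2$ and $N\Var p(x)\le\delta^{-C}$.
\item[(d)] $N\Var\|\psi\|_2^2\le K\delta^5$ and $N\Var X(F)\le K\delta\|F\|_\infty^2$.
\end{itemize}
\end{cor}
\begin{proof}
For (a), apply the proposition to $1$ and to $(1-n_x\cdot n+Cb^2)/3$.

For (b), we may assume $0\le f\le1$. By Lemma~\ref{lem:couple},
\[
|\cB(F,f)|\le K\int_{S_-}\chi\dot\psi+K\langle\chi,f\rangle+\ngl .
\]
By symmetry of $\cK$, we have $\int_{S_-}\chi\dot\psi\le C\delta\langle\chi,\cK f\rangle=C\delta\langle\cK\chi,f\rangle$. Now apply the proposition to $\chi$.

The first bound in (c) follows from (a) and \eqref{eq:varK}. Taking $f=g$ gives $N\Var\cE\le K\delta$. Given $\omega$, the number $|\Gamma|$ is Poisson with mean $N(\langle g,\Lambda g\rangle-\cE)\le CN\eta$. Therefore $\Var|\Gamma|\le KN\delta$.

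The remaining bounds follow from Lemma~\ref{lem:newman}. Up to additive constants and signs, $Np(x)$ and $N\|\psi\|_2^2=-N\partial_\ell(\F-m\ell)$ are the conditional means, given $\omega$, of
\[
\sum_{\gamma\in\Gamma}\frac{\cP(x,\gamma_0)}{p_-(\gamma_0)}\qquad\text{and}\qquad\sum_{\gamma\in\Gamma}\big(\tau(\gamma)+\partial_\ell\log p_-(\gamma_0)\big).
\]
The summands are nonnegative. On tame sets they are bounded by $C\delta^{-d}$ and $K\delta^2$ respectively.

Finally, let $0\le F\le1$. Given $\Gamma$, the variable $X(F)$ has variance at most $C\eta/N$, and its mean is a constant plus $\int_{A(\Gamma)}F$. By \eqref{eq:tame}, the lemma applies to $N\int_{A(\Gamma)}F$ with $M=K$.
\end{proof}

\section{Convexity of the effective potential}\label{sec:convex}

We now combine locality with translation invariance. Let $\cV$ be the span of the spherical harmonics of degree $k\le\delta^{-2}$ with $k\ne1$. Define
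\begin{gather*}
\cC=\{g\in\cV:\|g-g_0\|_{C^2}\le s_1^2\},\qquad\sq(f)=\sum_{k\ne1}q_k\|f^{(k)}\|^2_{L^2(\S)},\\
G(g,\ell)=-N^{-1}\log\E[1_\Sigma e^{-N\F}].
\end{gather*}
On $\cV$, the form $\sq$ is comparable to the square of the $H^{1/2}$ norm. The $C^2$ and $L^2$ norms on $\cV$ differ by a factor at most $\delta^{-C}$.

We have $\partial_\ell G=m-\E_g\|\psi\|_2^2$. For $g\in\cC$ and $\ell=j^2$, this is $O(s_1^{c_0})$ by Proposition~\ref{prop:rough}. The part of $\F$ inside $S_0$ gives $\partial_\ell^2G\le-c/\delta$ near $j^2$; see \eqref{eq:pole}. So the concave function $G(g,\cdot)$ has its maximum at a point $\ell(g)$ for which $(g,\ell(g))$ is admissible. We put
\[
\Phi(g)=G(g,\ell(g)),\qquad\bar X_F(g)=\E_{g,\ell(g)}X(F).
\]

\begin{proposition}\label{prop:convex}
Uniformly for $g\in\cC$ and $f\in\cV$,
\[
(1-\delta^{1/2})\,\sq(f)\le\tfrac12\nabla^2\Phi(g)[f,f]\le\sq(f)+K\delta\|f\|_{C^1}^2 .
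\]
\end{proposition}

\begin{proposition}\label{prop:grad}
For smooth $F$, uniformly for $g\in\cC$ and $f\in\cV$,
\[
\Big|\partial_f\bar X_F(g)-\int_\S Ff\Big|\le K\delta^{1/2}\|f\|_{H^{1/2}} .
\]
\end{proposition}

Both rest on the following sum rules. For a unit vector $e$, write $n_e=e\cdot n$.

\begin{lemma}\label{lem:sum}
With $\kappa=(d-1)/r_0-\ell g_0/p_0=d-1+O(\delta)$, we have
\begin{align}
\langle f,\cL n_e\rangle&=\kappa\langle f,n_e\rangle+O(\e^c\|f\|_{C^2}),\label{eq:sum1}\\
p_0\,\cB(F,n_e)&=\int_\S Fn_e+O(\e^c\|F\|_{C^1}).\label{eq:sum2}
\end{align}
In \eqref{eq:sum2}, the norm is taken over the shell $|r-1|\le3\eta$.
\end{lemma}
\begin{proof}
Take $v=e$ in Lemma~\ref{lem:ward}. The last two integrals in \eqref{eq:stress} vanish. With overwhelming probability, the first sum involves only points with $r\ge3/2$. Their contribution has mean zero and is independent of $\psi$ and $X(F)$.

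We use \eqref{eq:Tn} and the identity $\int_{S_0}e\cdot\nabla g=\frac{d-1}{r_0}\langle n_e,g\rangle$. They give
\[
\int_{S_0}e\cdot\sT n=2p_0\langle n_e,p-\kappa g\rangle+\mathsf Q,
\]
where
\[
\mathsf Q=\int_{S_0}\Big[n_e\big((p-p_0)^2-|\nabla g|^2+\ell(g-g_0)^2\big)-2(p-p_0)\,e\cdot\nabla g\Big].
\]
As a function of $p\in L^2$, the term $\mathsf Q$ has Lipschitz constant at most $\e^c$ on the range of $p$. So Corollary~\ref{cor:var}(c) gives $N\Var\mathsf Q\le\e^c$. For fixed $\omega$, the derivative of $\mathsf Q$ in the direction $f$ is $O(\e^c\|f\|_{C^2})$. Hence so is
\[
\frac d{dt}\E_{g+tf}\mathsf Q=\E_g\partial_f\mathsf Q-2N\Cov(\mathsf Q,\langle p,f\rangle).
\]

The first identity in \eqref{eq:ward} says that $\E_{g+tf}\int_{S_0}e\cdot\sT n$ is negligible. Differentiating in $t$ and using the symmetry of $\cL$ gives \eqref{eq:sum1}.

Since $\cB(F,n_e)=-2N\Cov(X(F),\langle p,n_e\rangle)$, the second identity in \eqref{eq:ward} gives
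\[
p_0\cB(F,n_e)=\E_g\partial_vX(F)+O(\e^c\|F\|_\infty).
\]
Given $\Gamma$, the points are Poisson off $A(\Gamma)$. The points with $r\le1+2\eta$ contribute $O(\eta\|F\|_{C^1})$ to $\E_g\partial_vX(F)$. The others contribute
\[
-\int_{r>1+2\eta}e\cdot\nabla(F\zeta)=\int_{r=1+2\eta}Fn_e .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
\noindent{\bf Step 1: the layer.} Let $\Lambda_k$ be the eigenvalue of $\Lambda$ in degree $k$. The variational principle in the annulus shows that $\Lambda_k$ increases with $k$, and that $\Lambda_k-\Lambda_0\le C\delta k^2$. Summing over $e$ in an orthonormal basis, we have the identity
\begin{multline*}
\langle f,\cL f\rangle=\sum_e\langle f^2n_e,\cL n_e\rangle+\langle f,(\Lambda-\Lambda_1)f\rangle\\
+\iint\cK(x,y)\Big[\tfrac12(f(x)-f(y))^2-f(x)^2(1-n_x\cdot n_y)\Big]dx\,dy .
\end{multline*}
For $f\in\cV$, the first term is $(d-1+O(\delta))\|f\|^2$ by \eqref{eq:sum1}. Since $\cK\ge0$, Corollary~\ref{cor:var}(a) yields
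\begin{equation}\label{eq:layerhess}
-K\delta\|f\|^2\le\langle f,\cL f\rangle-(d-1)\|f\|^2\le K\delta\|f\|_{C^1}^2 .
\end{equation}

\noindent{\bf Step 2: the interior.} The energy inside $S_0$ is $\sum_k\lambda_k(\ell)\|g^{(k)}\|^2$, where
\[
\lambda_k(\ell)=\frac1{r_0}\Big(k-\frac{xJ_{k+d/2}(x)}{J_{k+d/2-1}(x)}\Big),\qquad x=r_0\sqrt\ell .
\]
For $k\ge1$ we have $\lambda_k=q_k-(d-1)+O(k\delta)$, and the $\ell$-derivatives of $\lambda_k$ are bounded.

For $k=0$, put $h=j/\sqrt\ell-r_0$. The radial equation gives $\lambda_0=-1/h-(d-1)/2+O(h)$. With $\theta=\ell_*-\ell\asymp\delta$ and $c_*=2j^2/r_0^3$, we have $1/h=c_*/\theta-3/2+O(\delta)$. Therefore
\begin{equation}\label{eq:pole}
\lambda_0(\ell)=-c_*/\theta+\tilde\lambda_0(\ell),\qquad\tilde\lambda_0=2-d/2+O(\delta)=q_0-(d-1)+O(\delta),
\end{equation}
and $\tilde\lambda_0$ has bounded derivatives.

\noindent{\bf Step 3: the maximum over $\ell$.} We have $\nabla^2\Phi[f,f]=G_{ff}+G_{f\ell}^2/|G_{\ell\ell}|$. Let $M\asymp\delta$ and $f_0$ be the coordinates of $g$ and $f$ along the normalized constant function. We claim that
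\begin{equation}\label{eq:mixed}
G_{f\ell}=-\frac{2c_*Mf_0}{\theta^2}+O(K\delta)\|f\|,\qquad G_{\ell\ell}=-\frac{2c_*M^2}{\theta^3}+O(K\delta^2).
\end{equation}
The main terms come from the pole in \eqref{eq:pole}. The rest of the interior energy fits in the errors because $\|g\|\le C\delta$.

For the layer, let $\psi^f$ be the solution with data $f$. The $L^2$ norms of $\psi$ and $\psi^f$ over the layer are at most $C\delta^{3/2}$ and $C\delta^{1/2}\|f\|$. So $|\partial_f\partial_\ell\cE|\le C\delta^2\|f\|$ and $|\partial_\ell^2\cE|\le C\delta^5$. By Corollary~\ref{cor:var}(c) and (d), the covariance terms are at most $K\delta^2\|f\|$ and $K\delta^5$. This proves \eqref{eq:mixed}.

It follows that $G_{f\ell}^2/|G_{\ell\ell}|=2c_*f_0^2/\theta+O(K\delta)\|f\|^2$, which cancels the pole in $G_{ff}$. Thus
\[
\tfrac12\nabla^2\Phi[f,f]=\sum_k\big(q_k-(d-1)+O(k\delta)\big)\|f^{(k)}\|^2+\langle f,\cL f\rangle+O(K\delta)\|f\|^2 .
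\]
Now insert \eqref{eq:layerhess}, and use $q_k\ge c(k+1)$ for $k\ne1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grad}]
We have
\[
\partial_f\bar X_F=\cB(F,f)+N\Cov(X(F),\|\psi\|_2^2)\,\partial_f\ell(g).
\]
By \eqref{eq:mixed}, $|\partial_f\ell(g)|\le C\|f\|$. By Corollary~\ref{cor:var}(d), the second term is $O(K\delta^3)\|f\|$.

Take a smooth partition of unity $(\zeta_i)$ on the sphere, subordinate to caps of radius $b$ with bounded overlap and with centers $e_i$. Let $f_i$ be the mean of $f$ on the $i$th cap. The function $\chi_i=\exp(-\sqrt{1+|n-e_i|^2/(10b)^2})$ is slow, and $\zeta_i\le C\chi_i$. Write
\[
\cB(F,f)=\sum_if_i\,\cB(F\zeta_i,n_{e_i})+\sum_i\cB(F\zeta_i,f-f_in_{e_i}).
\]
Apply \eqref{eq:sum2} to the first sum and Corollary~\ref{cor:var}(b) to the second. We get
\[
\Big|\cB(F,f)-\int_\S Ff\Big|\le K\sum_i\langle\chi_i,|f-f_in_{e_i}|\rangle+C\delta\|f\| .
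\]
The sum on the right is at most
\[
Cb^{1-d}\iint e^{-c|x-y|/b}|f(x)-f(y)|\,dx\,dy+Cb^2\|f\| .
\]
By Cauchy--Schwarz and the integral formula for the $H^{1/2}$ norm, this is at most $Cb^{1/2}\|f\|_{H^{1/2}}$.
\end{proof}

\section{Gaussian fluctuations}\label{sec:clt}

Let $\pi$ be the probability measure on $\cC$ with density proportional to $e^{-N\Phi}$. Let $\Pi$ be the law $\pi(dg)\mu_{g,\ell(g)}(d\omega)$. Let $\cC'$ be defined like $\cC$, with half the radius. Theorem~\ref{thm:main} follows from two statements: $\Pi$ describes the conditioned environment seen from its center, and the fluctuations under $\Pi$ are Gaussian.

\begin{proposition}\label{prop:reduce}
The probability $\pi(\cC\setminus\cC')$ is negligible. Moreover, one can couple a path of law $\mu_T$, a point $y$, and a pair $(g,\omega)$ of law $\Pi$ so that, for every smooth $F$,
\begin{equation}\label{eq:transfer}
\int_WF(x-y)\,dx=\int F\zeta+X(F)+o(N^{-1/2})
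\end{equation}
in probability. In this coupling, with probability tending to one, $W\subset B(y,2)$ and $|W|\ge c$.
\end{proposition}

\begin{proposition}\label{prop:clt}
Under $\Pi$, the variable $\sqrt N(X(F)-\E_\Pi X(F))$ converges to a centered normal law with variance $\sum_{k\ne1}\|F^{(k)}\|^2_{L^2(\S)}/(2q_k)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take for $F$ a coordinate function. Then $\int F\zeta=0$, and $\E_\Pi X(F)=0$ by the symmetry $x\mapsto-x$. The limiting variance also vanishes. So the two propositions show that the barycenter of $W$ is $y+o(N^{-1/2})$ in probability. We may therefore replace $y$ by the barycenter in \eqref{eq:transfer}.

In the original units, $\rho^{-d/2}\mathsf W_T(F)$ is $\nu^{-1/2}\sqrt N$ times the resulting integral. This gives convergence to $\mathsf h(F)$, with a deterministic centering that is linear in $F$. Joint convergence follows by linearity. The limit has $0$ as its only median, so the centering may be replaced by $\mathsf m_T(F)$.
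\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clt}]
Write $\sq(f,f')$ for the bilinear form of $\sq$, and put $\xi=\sqrt N(g-\E_\pi g)$. Corollary~\ref{cor:var}(d) controls $X(F)-\bar X_F(g)$. Propositions~\ref{prop:convex} and \ref{prop:grad} together with (BL) control $\bar X_F(g)-\int_\S Fg$. They give
\[
\sqrt N\big(X(F)-\E_\Pi X(F)\big)=\int_\S F\xi+o(1)\quad\text{in }L^2 .
\]
By (BL) again, $\Var\int_\S F\xi\le C\|F\|^2_{L^2(\S)}$. So we may assume that $F|_\S$ has finitely many harmonics. Then $\int_\S F\xi=\sq(f,\xi)$, where $f=\sum_{k\ne1}F^{(k)}/q_k$.

By Proposition~\ref{prop:convex}, we can write $\nabla^2\Phi=2(1-\delta^{1/2})\sq+R$, where $0\le R\le\nabla^2\Phi$ and $R[f,f]=o(1)$ uniformly on $\cC$. The function $\partial_f\Phi-2(1-\delta^{1/2})\sq(f,g)$ has gradient $Rf$, and
\[
\langle Rf,(\nabla^2\Phi)^{-1}Rf\rangle\le R[f,f].
\]
By (BL), this function has variance $o(1/N)$.

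We may integrate by parts in $\cC$ with negligible error, by inserting a cutoff which equals one on $\cC'$. First, this shows that $\E_\pi\partial_f\Phi$ is negligible. Hence $\sqrt N\,\partial_f\Phi=2\sq(f,\xi)+o(1)$ in $L^2$. Second, with $Y=\sq(f,\xi)$, it gives
\[
2\,\E_\pi[Ye^{i\theta Y}]=i\theta\,\sq(f)\,\E_\pi e^{i\theta Y}+o(1),
\]
locally uniformly in $\theta\in\R$. So the characteristic function of $Y$ converges to $e^{-\theta^2\sq(f)/4}$. Since $\sq(f)=\sum_{k\ne1}\|F^{(k)}\|_{L^2(\S)}^2/q_k$, the proof is complete.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduce}}

We first restore the constraint $\|\psi\|_2^2=m$. We then integrate out $g$ and the center, which recovers the weight $e^{-Nm\lambda}$. The last step brings in the path.

\medskip\noindent{\bf Step 1: the constraint.} For $\omega\in\Sigma$ put
\[
\cH(\omega,g)=\max_{\ell<\ell_*}\F(\omega,g,\ell),\qquad\mathsf M(dg,d\omega)=1_{\cC}(g)1_\Sigma\,e^{-N\cH}\,dg\,\P(d\omega).
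\]
The function $\F$ is concave in $\ell$, and $\partial_\ell^2\F\le-c/\delta$ for $|\ell-j^2|\le\delta^2$. At admissible parameters, $\partial_\ell\F=m-\|\psi\|_2^2=O(\e^c)$. Hence, at $\ell=\ell(g)$,
\[
0\le\cH-\F\le C\delta\,(m-\|\psi\|_2^2)^2 .
\]
By the definition of $\ell(g)$, the mean of $\|\psi\|_2^2$ is $m$. So Corollary~\ref{cor:var}(d) gives $N\E_g(\cH-\F)=o(1)$, uniformly on $\cC$.

Therefore the $g$-marginal of $\mathsf M$ has density $(1+o(1))e^{-N\Phi}$, uniformly. After normalization, $\mathsf M$ is within $o(1)$ of $\Pi$ in total variation.

\medskip\noindent{\bf Step 2: integrating out $g$.} Let $\omega\in\Sigma$. Let $\lambda^0$ and $u^0$ be the principal eigenvalue and eigenfunction of $B_{1+\eta}\setminus\ob$, with $\|u^0\|_2^2=m$. Let $\hat g$ be the restriction of $u^0$ to $S_0$. The pair $(\hat g,\lambda^0)$ is a critical point of $\F$. Hence $\cH(\omega,\hat g)=m\lambda^0$ and $\nabla\cH(\omega,\hat g)=0$. The spectral gap of $B_{1+\eta}$ gives $\|\hat g-g_0\|_{H^{1/2}}\le C\eta^{1/2}$.

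Consider $g$ within $\eta^{1/3}$ of $g_0$ in $H^{1/2}$. The maximizing $\ell$ is then within $\e^c$ of $j^2$, and $\nabla^2\cH[f,f]=\F_{ff}+\F_{f\ell}^2/|\F_{\ell\ell}|$. The exterior energy, the exterior solutions and the exterior Green function are monotone in the domain. They lie between their values for $B_{1-\eta}$ and $B_{1+\eta}$. So $\nabla^2\cH[f,f]$ is within $\e^c\|f\|_{H^{1/2}}^2$ of its value $2\mathsf a(f)$ for the domain $B_1$ at $g=g_0$.

The form $\mathsf a$ is diagonal in spherical harmonics. It satisfies $c\|f\|^2_{H^{1/2}}\le\mathsf a(f)\le\delta^{-C}\|f\|^2_{H^{1/2}}$. Indeed, the layer contributes at least $c\|f\|^2_{H^{1/2}}+c\|f\|^2/\delta$, and the rest is at least $-C\|f\|^2$ by the cancellation following \eqref{eq:mixed}. Taylor's formula now gives
\begin{equation}\label{eq:taylor}
\cH(\omega,g)=m\lambda^0+(1+O(\e^c))\,\mathsf a(g-\hat g)\qquad(g\in\cC).
\end{equation}

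The function $u^0$ is a bounded solution in $B_{1-\eta}$, so the part of $\hat g$ of degree above $\delta^{-2}$ is negligible. Put $\mathfrak c_1=\int_\cV e^{-N\mathsf a(f)}df$. Since $\dim\cV\le\delta^{-C}$, we obtain
\begin{equation}\label{eq:laplace}
\int_\cC e^{-N\cH}dg\le(1+o(1))\,\mathfrak c_1\,e^{-Nm\lambda^0}\exp\big(-(1+O(\e^c))N\mathsf a(\hat g^{(1)})\big).
\end{equation}
If $\|\hat g-g_0\|_{C^2}\le s_1^2/4$, then equality holds in \eqref{eq:laplace}, and $\cC\setminus\cC'$ carries a negligible fraction of the integral.

\medskip\noindent{\bf Step 3: integrating out the center.} Define a measure on triples by
\[
\mathsf J(dy,dg,d\omega)=U^+(y)\,dy\ \mathsf M(dg,d(\omega-y)).
\]
Write $\lambda^y,u^y,\hat g^y$ for the objects of Step 2 attached to $\omega-y$. Keep $\lambda,u$ for the free model. Note that $\lambda^y\ge\lambda$ for $y\in B_1$.

Call $\omega$ good if the conclusion of Proposition~\ref{prop:rough} holds in the free model with $s=\e^{1/2}$. For good $\omega$, interior estimates show that $u$ is $C^2$-close to $U(\cdot-z)$ near $z$. So $u$ has a unique critical point $z_*$ near $z$, and $|z_*-z|\le C\e^{c_0/2}$. We distinguish two ranges of $y$.

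If $|y-z|\le\eta/2$, then $\omega-y\in\Sigma$. By (c) and (d) of Proposition~\ref{prop:rough}, the differences $\lambda^y-\lambda$ and $\|u^y-u(y+\cdot)\|_{H^1}$ are negligible. The degree one part of a solution of $\Delta u+\lambda u=0$ is determined by its gradient at the center. Hence
\[
(\hat g^y)^{(1)}=(c_2+o(1))(y-z_*)\cdot n+\ngl ,
\]
with a constant $c_2\ne0$, where $o(1)$ stands for a small matrix. If moreover $|y-z_*|\le s_1^3$, then $\|\hat g^y-g_0\|_{C^2}\le s_1^2/4$.

If $|y-z|>\eta/2$ and $\omega-y\in\Sigma$, then (c) gives $|y-z|\le\eta+C\e^{c_0/2}$. Thus $B(y,1+\eta)$ contains $B(z,1-C\e^{c_0/2})$. By (d), $u^y$ is within $C\e^{c_0/4}\ll\eta$ of $u(y+\cdot)$ in $H^1$. So $\|(\hat g^y)^{(1)}\|\ge c\eta$, and such $y$ contribute negligibly by \eqref{eq:laplace}.

The integral over $y$ is therefore Gaussian. On good environments, the $\omega$-marginal of $\mathsf J$ equals
\begin{equation}\label{eq:Jmarg}
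\mathfrak c\,\big(U^+(z)+o(1)\big)\,e^{-Nm\lambda}\,\P(d\omega),
\end{equation}
where $\mathfrak c\ge\e^C\mathfrak c_1$ is deterministic. By \eqref{eq:laplace}, the other environments have $\mathsf J$-mass $\mathfrak cZ\,\ngl$. The same bound holds for the mass of $\{g\notin\cC'\}$ and of $\{|y-z|>\eta/2\}$.

\medskip\noindent{\bf Step 4: the path.} Let $w_x(\omega)$ be the probability that the path started at $x$ stays in $B_5\setminus\ob$ up to time $Nm$. When $\lambda\le C$, we have
\[
\int w_x\,dx\ge e^{-Nm\lambda}\Big(\int u\Big)^2\Big/m\ge ce^{-Nm\lambda}.
\]
By translation invariance and (C), it follows that $\E w_0\ge cZ$.

We always have $w_0\le Ce^{-\lambda(Nm-1)}$. For good $\omega$, the spectral gap gives
\begin{equation}\label{eq:w0}
w_0=e^{-Nm\lambda}\Big(m^{-1}U^+(z)\int U^++o(1)\Big).
\end{equation}
In particular $\E_Q[U^+(z);\text{good}]\ge c$, so $\mathsf J$ has total mass at least $c\,\mathfrak cZ$. In the variables $y$ and $(g,\omega-y)$, the measure $\mathsf J$ is a product with second factor $\mathsf M$. With Step 1, this proves that $\pi(\cC\setminus\cC')$ is negligible.

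Let $\mathsf A$ be the joint law of the path and $\omega$, conditioned on the path staying in $B_5\setminus\ob$. By (C), its path marginal is within $o(1)$ of $\mu_T$. By \eqref{eq:Jmarg} and \eqref{eq:w0}, its $\omega$-marginal is within $o(1)$ of that of the normalized $\mathsf J$.

Sample the path and $\omega$ from $\mathsf A$, and then sample $(y,g)$ from the conditional law of $\mathsf J$ given $\omega$. The law of $(g,\omega-y)$ is then within $o(1)$ of $\Pi$. Outside an event of probability $o(1)$, the conditional density of $y$ is at most $\e^{-C}$.

By (c) and (d), the expansion \eqref{eq:w0} also holds for the path confined to $B(z,1+\eta/4)\setminus\ob$. Hence $W\subset B(y,1+2\eta)$ with probability tending to one.

It remains to compare the sausage with the points. Under $\mathsf A$, given the path, $\omega$ is a Poisson process off $W$. Fix a deterministic $y$, and suppose that $W\subset B(y,1+2\eta)$. If $|B(y,1-\eta)\setminus W|>\eta$, then $\omega-y\in\Sigma$ has conditional probability at most $e^{-N\eta}$. Otherwise, the statistic $X(F)$ of $\omega-y$ has conditional mean
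\[
\int_WF(x-y)\,dx-\int F\zeta
\]
and conditional variance at most $C\eta/N$. By Bernstein's inequality, it is within $\eta^{1/4}N^{-1/2}$ of this mean with overwhelming probability.

These exceptional probabilities are negligible uniformly in $y$. They remain so after integration against a density bounded by $\e^{-C}$. This proves \eqref{eq:transfer} and the bound $|W|\ge c$. A further coupling, which succeeds with probability $1-o(1)$, makes the marginals exactly $\mu_T$ and $\Pi$. \qed

\begin{thebibliography}{99}
\bibitem{AC} H.~W. Alt and L.~A. Caffarelli. Existence and regularity for a minimum problem with free boundary. \emph{J. Reine Angew. Math.} 325 (1981).
\bibitem{BB} R. Bauerschmidt and T. Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276 (2019).
\bibitem{BC} N. Berestycki and R. Cerf. The random walk penalised by its range in dimensions $d\ge3$. \emph{Ann. H. Lebesgue} 4 (2021).
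\bibitem{Bo} E. Bolthausen. Localization of a two-dimensional random walk with an attractive path interaction. \emph{Ann. Probab.} 22 (1994).
\bibitem{Bou} N. Bouchot. Scaling limits for the random walk penalized by its range in dimension one. arXiv:2202.11953.
\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).
\bibitem{BDV} L. Brasco, G. De Philippis and B. Velichkov. Faber--Krahn inequalities in sharp quantitative form. \emph{Duke Math. J.} 164 (2015).
\bibitem{DFSX20} J. Ding, R. Fukushima, R. Sun and C. Xu. Geometry of the random walk range conditioned on survival among Bernoulli obstacles. \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{DFSX21} J. Ding, R. Fukushima, R. Sun and C. Xu. Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles. \emph{Ann. Probab.} 49 (2021).
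\bibitem{DX19} J. Ding and C. Xu. Poly-logarithmic localization for random walks among random obstacles. \emph{Ann. Probab.} 47 (2019). arXiv:1703.06922.
\bibitem{DX20} J. Ding and C. Xu. Localization for random walks among random obstacles in a single Euclidean ball. \emph{Comm. Math. Phys.} 375 (2020). arXiv:1807.08168.
\bibitem{DV} M.~D. Donsker and S.~R.~S. Varadhan. Asymptotics for the Wiener sausage. \emph{Comm. Pure Appl. Math.} 28 (1975).
\bibitem{Fu} R. Fukushima. Asymptotics for the Wiener sausage among Poissonian obstacles. \emph{J. Stat. Phys.} 133 (2008).
\bibitem{GK} H.-O. Georgii and T. K\"uneth. Stochastic comparison of point random fields. \emph{J. Appl. Probab.} 34 (1997).
\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Ne} C.~M. Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74 (1980).
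\bibitem{Po} T. Povel. Confinement of Brownian motion among Poissonian obstacles in $\R^d$, $d\ge3$. \emph{Probab. Theory Related Fields} 114 (1999).
\bibitem{Sc} U. Schmock. Convergence of the normalized one-dimensional Wiener sausage path measures to a mixture of Brownian taboo processes. \emph{Stochastics Stochastics Rep.} 29 (1990).
\bibitem{Sz91} A.-S. Sznitman. On the confinement property of two-dimensional Brownian motion among Poissonian obstacles. \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{Sz98} A.-S. Sznitman. \emph{Brownian Motion, Obstacles and Random Media}. Springer, 1998.
\bibitem{We} M.~S. Wertheim. Correlations in the liquid--vapor interface. \emph{J. Chem. Phys.} 65 (1976).
\bibitem{WR} B. Widom and J.~S. Rowlinson. New model for the study of liquid--vapor phase transitions. \emph{J. Chem. Phys.} 52 (1970).
\end{thebibliography}
\end{document}
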